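# The Cheng–Yau conjecture for smoothly bounded pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded pseudoconvex domain in $\mathbb C^n$ with $C^\infty$ boundary has an Einstein Bergman metric only if it is biholomorphic to the ball. No finite type, analyticity or symmetry assumption is made.

## 1. Introduction

Let $K_\Omega$ be the Bergman kernel on the diagonal of a bounded domain $\Omega\subset\mathbb C^n$. The Bergman invariant is
$$J_\Omega=\det(\partial_i\partial_{\bar j}\log K_\Omega)/K_\Omega .$$
On the ball it equals $J_n=(n+1)^n\pi^n/n!$.

We prove the following statement. It goes back to Cheng [C] and Yau [Y] and is known as the Cheng–Yau conjecture; see [HHL].

**Theorem A.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary. Its Bergman metric is Einstein if and only if $\Omega$ is biholomorphic to the unit ball.*

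The conjecture was previously known in the following cases.

- Strongly pseudoconvex domains: Fu–Wong [FW] and Nemirovski–Shafikov [NS] for $n=2$, and Huang–Xiao [HX] for all $n$. Huang–Li [HL] extended this to Stein manifolds.
- Domains of finite type in $\mathbb C^2$: Savale–Xiao [SX].
- Domains with real analytic boundary, or with a weakly pseudoconvex $h$-extendible point: Hsiao–Huang–Li [HHL].
- Reinhardt domains: Yuan [Yu].
- Domains with certain exponentially flat boundary points: Jaiswal [J].

These results leave open both the general case in $\mathbb C^2$ and the finite type case in $\mathbb C^3$. Our new contribution is the following.

**Theorem B.** *Let $\Omega$ be as in Theorem A, and let $S\subset\partial\Omega$ be the set of strongly pseudoconvex points. If $S$ is spherical and $S\ne\partial\Omega$, then $J_\Omega\not\equiv J_n$.*

*Proof of Theorem A from Theorem B.* It is known that if the Bergman metric is Einstein, then $J_\Omega\equiv J_n$ and $S$ is spherical. This is the argument of [FW, HX] in the local form of [HL, §§3–4], combined with the localization of the Bergman kernel [E]; see also [SX, HHL]. Theorem B gives $S=\partial\Omega$, and [NS, HX] show that $\Omega$ is biholomorphic to the ball. The converse is clear. ∎

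On these domains an extremal Bergman metric is Einstein, by Ebenfelt–Ganguly [EG, Theorem 1.1]; see also Li–Liu [LL]. Hence:

**Corollary.** *If the Bergman metric of such a domain has constant scalar curvature, or is merely extremal, then the domain is biholomorphic to the ball.*

**Method.** We do not scale at a prescribed boundary point. Instead we maximize a function on $S$ that measures the degeneration of the Levi form, in the spirit of the Zalcman–Pang lemma [Z]. Near the maximum points, $S$ converges to a sphere with cone angle greater than $2\pi$, possibly infinite, along a complex hyperplane section. The Bergman invariant of the corresponding domain is not identically $J_n$.

Two ideas from elsewhere are essential. One is the observation of Boas–Straube [BS] that D'Angelo's 1-form is closed on the null space of the Levi form; we use a quantitative version. The other is Bryant's conservation law for Bochner–Kähler metrics [B].

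## 2. Set-up

Assume the hypotheses of Theorem B. Put $m=n-1$ and $M=\partial\Omega$, and recall that $M$ is connected. Vectors in the complex tangent bundle $\mathcal H$ are called horizontal.

Fix a smooth real 1-form $\theta$ with kernel $\mathcal H$ whose Levi form $h$ has eigenvalues $\lambda_i\in[0,1]$ relative to the Euclidean metric. Fix a smooth real vector field $T$ on $M$ with $\theta(T)=1$, and put
$$\alpha=\iota_Td\theta=\mathcal L_T\theta .$$
On $S$ let $\nabla,R,A$ be the Tanaka–Webster connection, curvature and torsion. Norms and lengths on $S$ refer to $h$ unless stated otherwise.

**Some horizontal path joins $S$ to $M\setminus S$.** Otherwise the flows of horizontal vector fields preserve $S$, and hence its nonempty frontier. By Sussmann's orbit theorem the frontier is then a union of immersed complex hypersurfaces. This is impossible at a point of the frontier where $|z|^2$ is largest.

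**The operation $\sharp$.** The horizontal connection of $e^f\theta$, its curvature, and the horizontal covariant derivatives of its curvature are given by universal formulas. Apart from a power of $e^f$, these involve $f$ only through $df|_{\mathcal H}$ and its horizontal covariant derivatives. We drop the power of $e^f$, substitute $\alpha$ for $df$, and mark the result by $\sharp$.

Where $df=\alpha$, the Reeb field of $e^f\theta$ is parallel to $T$. Therefore
$$\nabla^\sharp_{\bar W}Z=\pi[\bar W,Z]\qquad(Z,W\in T^{1,0}M),\tag{1}$$
where $\pi$ is the projection to $T^{1,0}M$ along $T^{0,1}M\oplus\mathbb CT$. This part of $\nabla^\sharp$ is smooth on all of $M$.

**The scale function.** Let $E:T^{1,0}M\to\mathbb C^n$ be the inclusion, and let $E_k=\Lambda^kE$. Then $|E_k|^2$ is the $k$th elementary symmetric function of the $1/\lambda_i$. Put
$$y_k=\log|E_k|^2\quad(1\le k\le m),\qquad \ell=y_m=-\log(\lambda_1\cdots\lambda_m).$$
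The function $\ell$ is proper and unbounded on $S$.

We will choose large constants $\kappa$ and $C_1\ge\kappa^2$. Constants denoted by $C$, or implied by $\lesssim$, do not depend on them unless this is stated. Define
$$\mathcal F_1=C_1|E_1|^2+\sum_{k=1}^m\frac{|(\nabla^\sharp)^{1,0}E_k|^2}{|E_k|^2},\qquad
\mathcal K=\sum_{i=0}^{5}\big(|\nabla^iR|+|\nabla^iA|\big)^{2/(i+2)},$$
where all derivatives are horizontal. Let $\mathcal F=\max(\mathcal F_1,\mathcal K)$.

By (1), $(\nabla^\sharp_{\bar W}E)(Z)=\theta([\bar W,Z])\,Tz$. Also $|\alpha|\lesssim|E_1|$. Hence
$$|d_{\mathcal H}y_k|\lesssim\mathcal F^{1/2}.\tag{2}$$
We also have
$$k\ell/m\le y_k\le ky_1\le k\log\mathcal F,\qquad \log\mathcal F\le \log C_1+C(1+\ell).\tag{3}$$

## 3. Charts

Let $\mathbb H$ be the Heisenberg group over $\mathbb C^m$, with horizontal coordinates $\zeta$, contact form $\theta_0$, standard frame $Z_a$ and Reeb field $\partial_0$. Let $B$ be a small fixed box about $0$, which we may shrink finitely many times.

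An object on $B$ is *bounded* if it is uniformly bounded in every $C^k$. By interpolation, a bounded object that is $O(\delta^c)$ in the sup norm is $O(\delta^{c'})$ in every $C^k$, for all $c'<c$. We write $\approx$ for equality up to $O(\delta^{1/3})$ in every $C^k$.

Call $(p,\delta)$ *admissible* if $p\in S$ and $\mathcal F\le1/\delta$ along all horizontal paths in $S$ that start at $p$ and have length at most $\sqrt\delta$. In particular $\delta\le1/C_1$ is small.

**Lemma 1.** *For admissible $(p,\delta)$ there is a CR local diffeomorphism $G:B\to S$ with $G(0)=p$ and the following properties. All objects are pulled back by $G$.*

*(a) $\theta/\delta=e^{-u}\theta_0$, with $u(0)=0$ and $du(0)=0$. The maps $G,u$ and the vector field $\delta T$ are bounded.*

*(b) There is a bounded function $f$ with $f(0)=0$ and $df\approx\alpha$ such that $\hat\theta=e^f\theta/\delta$ has zero torsion.*

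*(c) Use the norm, connection and Reeb field $\xi$ of $\hat\theta$. The tensors $e_k=E_k/|E_k(0)|$ are bounded and bounded away from zero, and $\nabla_{\bar Z_a}e_k\approx0\approx\nabla_\xi e_k$.*

*Proof.* **Existence.** Choose a local CR equivalence $\Phi:(S,p)\to(\mathbb H,0)$ and write $\Phi^*\theta_0=e^u\theta/\delta$. Using the isotropy group of the sphere, arrange that $u(p)=0$ and $du(p)=0$. Local CR equivalences of the sphere are projective [A], so $\Phi$ continues along paths in $S$.

Apply the transformation laws of the pseudohermitian tensors $A_{ab},P_{a\bar b},T_a$ of [GG, §2], which all vanish for $\theta_0$. They form a closed first-order system along horizontal paths. The unknowns are $u$, its horizontal gradient and its Reeb derivative. The right side is polynomial in the unknowns, the curvature and torsion of $\theta/\delta$, and the first horizontal derivatives of these two tensors.

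Thus $u$ and its horizontal derivatives of order at most five are uniformly bounded along paths of length $c\sqrt\delta$, for a small fixed $c$. By (2) these paths stay in a compact subset of $S$. So all short horizontal paths from $0$ lift to $S$. Lifting a continuous family of such paths ending at the points of $B$ defines $G$. It satisfies $|Z_aG|^2\lesssim\delta|E_1|^2\le1/C_1$.

**Regularity.** Write $D$ for horizontal derivatives on $\mathbb H$. The Reeb field of $\theta$ is $T+X_\alpha$, where $X_\alpha$ is horizontal and $\iota_{X_\alpha}d\theta=-\alpha$ on $\mathcal H$. The transformation law for Reeb fields gives
$$\delta T=e^u\partial_0+\sum_a(b_aZ_a+\bar b_a\bar Z_a),$$
where the $b_a$ are uniformly smooth functions of $(G,DG,u,Du)$. Since $G$ is CR, its sub-Laplacian $\Delta_0G$ is a constant multiple of $\partial_0G$.

Next, $A(Z,W)$ is a constant multiple of $d\theta([T+X_\alpha,Z],W)$. This is $(\nabla_Z\alpha)(W)$ plus a tensor that is smooth on $M$. Together with the transformation law for $A$, we obtain
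$$\Delta_0G=F(G,DG,u,Du),\qquad Z_aZ_b(e^u)=F_{ab}(G,DG,D^2G,u,Du),\tag{4}$$
with uniformly smooth $F$ and $F_{ab}$.

The real solutions of $Z_aZ_b\sigma=0$ are the Hamiltonians of infinitesimal CR automorphisms. They are polynomials of weight at most four. By duality between homogeneous polynomials and left-invariant operators, this implies:

> $(*)$ For real $\sigma$, every derivative of weight five is a linear combination of derivatives of weight three of the $Z_aZ_b\sigma$ and their conjugates.

We use the Folland–Stein Hölder spaces $\Gamma_s$ and interior estimates [FS]. Initially $u\in\Gamma_{9/2}$ and $DG\in L^\infty$, so iterating the first equation in (4) gives $G\in\Gamma_{11/2}$. Suppose $u\in\Gamma_s$ and $G\in\Gamma_{s+1}$ for a half-integer $s\ge9/2$. The second equation and $(*)$ give $u\in\Gamma_{s+1}$, and the first then gives $G\in\Gamma_{s+2}$. This proves (a).

**Torsion.** Let $X,Y$ be constant linear combinations of a smooth local horizontal frame of $M$. Write $[T,X]=-\alpha(X)T+X'$ with $X'$ horizontal, and likewise for $Y$. Since $d\alpha=\mathcal L_Td\theta$,
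$$d\alpha(X,Y)=T\big(d\theta(X,Y)\big)-d\theta(X',Y)-d\theta(X,Y').$$
Take the frame to consist of $(1,0)$ fields and their conjugates. The inequality $|dg|\le C\sqrt g$ for nonnegative $C^2$ functions gives
$$|T\,h(X,X)|\lesssim|X|_{\rm Euc}\,|X|_h .$$

A horizontal vector of size one in the chart has $|X|_{\rm Euc}\lesssim1$ and $|X|_h\lesssim\sqrt\delta$. Polarization and Cauchy–Schwarz therefore give $d\alpha(X,Y)=O(\sqrt\delta)$ for two such vectors. Also $d\alpha(\delta T,X)=O(\delta)$. By interpolation and the Poincaré lemma there is $f$, with $f(0)=0$, such that $df-\alpha=O(\delta^c)$ in every $C^k$, for all $c<1/2$.

With the same error, the Reeb field of $e^f\theta/\delta$ is $e^{-f}\delta T$. Its torsion on $(1,0)$-vectors $Z,W$ of size one is therefore a multiple of $d\theta(Z',W)+O(\delta^c)$, which is $O(\delta^c)$. Thus $Z_aZ_b(e^{u-f})\approx0$. By $(*)$ and Taylor's theorem, $e^{u-f}\approx\sigma$ for an exact real solution of $Z_aZ_b\sigma=0$ with $\sigma(0)=1$. Replacing $f$ by $u-\log\sigma$ proves (b).

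**The tensors $E_k$.** Write $\xi=b\,\delta T+X+\bar X$, where $b$ is bounded and $X\approx0$ has type $(1,0)$. Then $\xi G=b\delta\,Tz+E(X)$. Since $G$ is CR and the torsion vanishes,
$$(\nabla_{\bar W}E)(Z)=\hat\theta([\bar W,Z])\,\xi G,\qquad(\nabla_\xi E)(Z)=Z(\xi G),$$
and $\nabla^{1,0}E$ is symmetric. Hence $\nabla_{\bar Z_a}E$ and $\nabla_{\xi-X}E$ have the form
$$B_1E+EB_2+\delta B_3,\qquad B_1\approx0,\quad B_2\approx0,\quad B_3\text{ bounded}.$$

In the chart, $|E_k|\gtrsim\sqrt\delta\,|E_{k-1}|$. So the derivatives of $e_k$ along $\bar Z_a$ and $\xi-X$ are linear in $e_k$ and $e_{k-1}$, with coefficients $\approx0$. (For $k=1$, read $e_{k-1}$ as $1$.) This system is elliptic. By (2), the $|e_k|$ are uniformly bounded above and below. Elliptic estimates now prove (c). ∎

In a chart we always use $\hat\theta$. For real $\varphi$ we write $\partial\varphi=(\nabla_a\varphi)$ and $\Delta\varphi=\operatorname{Re}\sum_a\nabla_{\bar a}\nabla_a\varphi$ in a unitary frame. Let
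$$d=\sqrt\delta\,|E_1(p)|_h ,$$
which measures the Euclidean size of the chart. Up to errors $O(\delta^{1/3})$ we have, at the origin,
$$\begin{gathered}
|\partial f|+\big|\partial|G|^2\big|\lesssim d,\qquad|\Delta f|\lesssim d^2,\\
\Delta|G|^2=d^2,\qquad\Delta\ell=\operatorname{Scal}(\hat\theta)+O(d^2).
\end{gathered}\tag{5}$$
The bound for $\Delta f$ holds because $(\nabla^\sharp_{\bar W}\alpha)(Z)$ is smooth on $M$, by (1). The formula for $\Delta|G|^2$ uses $\xi G\approx0$. For the last formula, note that
$$y_k=\log|e_k|^2+kf+\text{const}.$$
Moreover, $e_m$ is a scalar $(m,0)$-form times a unit vector in $\Lambda^m\mathbb C^n$ that is locally smooth on $M$. Now apply (c) and the Ricci identity.

## 4. Curvature in a chart

Since $\hat\theta$ is torsion-free and spherical, the quotient by its Reeb flow is Bochner–Kähler [W]. In a unitary frame its curvature is
$$R_{i\bar jk\bar l}=-(Q_{i\bar j}\delta_{kl}+Q_{k\bar l}\delta_{ij}+Q_{i\bar l}\delta_{kj}+Q_{k\bar j}\delta_{il})$$
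for a Hermitian matrix $Q$. Write $Q=H+\frac\mu2I$ with $\mu=\operatorname{tr}H$. Then $\operatorname{Scal}=-(m+1)(m+2)\mu$.

Bryant's structure equations [B, §2] say that, with $t=\partial\mu$ and a real function $V$,
$$\begin{gathered}
\nabla_kH_{i\bar j}=t_i\delta_{kj},\qquad\nabla_kt_i=0,\\
\nabla_{\bar j}t_i=(H^2+\mu H+VI)_{i\bar j},\qquad\partial V=(H+\mu I)t .
\end{gathered}\tag{6}$$
For $m=1$, the equation $\nabla_1t_1=0$ is the vanishing of Cartan's tensor, and the others follow from the definitions and the Ricci identity.

Differentiation using (6) shows that Bryant's polynomial
$$\det(x-H)\big(x^2+\mu x+V+t^*(x-H)^{-1}t\big)=x^{m+2}+\sum_{k=2}^{m+2}c_kx^{m+2-k}\tag{7}$$
has constant coefficients.

**Lemma 2.** *If all $c_k$ vanish, then $H\ge0$, $\operatorname{rank}H\le1$, $|t|^2=\mu^3$ and $V=\mu^2$.*

*Proof.* Let $\mu_1,\dots,\mu_r$ be the nonzero eigenvalues of $H$. The second factor in (7) equals $x^{r+2}/\prod_i(x-\mu_i)$, and all its poles are simple with positive residues. So the $\mu_i$ are distinct, and
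$$\mu_i^{r+2}\Big/\prod_{k\ne i}(\mu_i-\mu_k)>0 .$$
With the $\mu_i$ in increasing order, the denominators alternate in sign. The numerators change sign at most once, and not at all if $r=2$. Hence $r\le1$. The identity $x^3/(x-\mu)=x^2+\mu x+\mu^2+\mu^3/(x-\mu)$ gives the rest. ∎

Consider now a sequence of charts with $\delta\to0$. We pass to subsequences freely. A quantity is *negligible* if it is $O(\delta^c)$ for some $c>0$. A bounded sequence that is not negligible has size $\delta^{o(1)}$ along a subsequence.

Call the sequence of charts *flat* if $(H,t,V)$ is negligible. By (6) and Gronwall's inequality, it suffices to check this at one point of each chart.

**Lemma 3.** *If $\delta/\lambda_{\max}(p)$ is negligible, then a subsequence of the charts is flat.*

*Proof.* Choose unitary coordinates in which $\partial_{z_1},\dots,\partial_{z_m}$ span $T_p^{1,0}M$ and $\partial_{z_1}$ is an eigenvector for $\lambda_{\max}$. Let $L_i=\partial_{z_i}+v_i\partial_{z_n}$ be tangent to $M$. Put
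$$\tau=(\delta/\lambda_{\max}(p))^{1/2},\qquad X=\tau L_1 .$$
In the chart, $|E_{m-1}|/|E_m|\asymp1/\tau$. Cramer's rule and Lemma 1(c) therefore show that $X$ is bounded. Since $|X(0)|=1$, we may work on a smaller box where $|X|\ge1/2$.

The bracket $[\bar L_i,L_1]$ annihilates $z_1,\dots,z_m$ and their conjugates. It is therefore $h(L_1,L_i)$ times a smooth vector field. By (1), $\nabla^\sharp_{\bar Z_a}X$ has Euclidean size $O(\delta)$, and so has size $O(\sqrt\delta)$ in the chart. Also $[e^{-f}\delta T,X]$ is negligible, because $Xf\approx\tau\alpha(L_1)$. Thus $\nabla_{\bar Z_a}X$ and $\nabla_\xi X$ are negligible.

Let $\eta_1$ be the $(1,0)$-form dual to $\bar X$, and let $\eta_{k+1}=\nabla_{\bar X}\eta_k$. Up to a constant factor, $\eta_k=\mathcal L_{\bar X}^k\hat\theta$. Now $\bar Xf$ is negligible, and
$$\mathcal L_{\bar X}^k(\theta/\delta)=O(\tau^k/\delta)$$
because $\theta$ and $L_1$ are smooth on $M$. Hence $\eta_k$ is negligible for large $k$. Let $k_0\ge1$ be the last index for which it is not. Then $|\eta_{k_0}|\ge\delta^{o(1)}$ on some ball $B'$ of radius $\delta^{o(1)}$.

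Introduce the formal series
$$\Pi=\sum_{k\ge1}\frac{x^k}{k!}\eta_k,\qquad q=Q\Pi+\tfrac12(t^*\Pi)\Pi .$$
Write $a\odot b=a\otimes b+b\otimes a$. We claim that, coefficientwise modulo negligible terms,
$$\nabla^{1,0}\Pi=q\odot\Pi.\tag{8}$$
Put $\mathfrak d=\partial_x-\nabla_{\bar X}$. Then $\mathfrak d\Pi=\eta_1$, and (6) gives $\mathfrak dq=Q\eta_1-\frac12(t^*\Pi)\eta_1$. So $\mathfrak d$ of the right side of (8) is
$$Q\eta_1\odot\Pi+Q\Pi\odot\eta_1 .$$
The Ricci identity gives the same expression for $\mathfrak d$ of the left side. Both sides vanish at $x=0$, which proves (8).

Modulo negligible terms, $q$ is a polynomial in $x$, and the left side of (8) has degree at most $k_0$. On $B'$ the series $\Pi$ has degree exactly $k_0$. Compare coefficients from the top down, using $|a\odot b|\ge|a||b|$. All coefficients of $q$ of positive degree are then negligible on $B'$. The coefficient of $x$ is $Q\eta_1$, so $\det Q$ is negligible on $B'$. By interpolation, so are its derivatives.

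By (6), the $m$th covariant derivative of $\det Q$ in a $(1,0)$ direction $v$ is $3\cdot2^{-m}m!\,t(v)^m$. Hence $t$ is negligible on $B'$, and so is
$$\bar\nabla t=Q^2+(V-\mu^2/4)I .$$
Applying this matrix to $\eta_1$ shows that $V-\mu^2/4$ is negligible. Therefore $Q$ and $V$ are negligible on $B'$. ∎

## 5. Choice of points

Put
$$y_0=\log\mathcal F+\sum_{k=1}^my_k,\qquad Y=(y_0,\dots,y_{m-1}),\qquad\Lambda=\limsup_{\ell\to\infty}|Y|/\ell,$$
where $|Y|$ is the Euclidean norm. The number $\Lambda$ is finite and does not depend on $C_1$.

Let $\Lambda_*$ be the value of $|Y|/\ell$ obtained by setting $\log\mathcal F=\ell/m$ and $y_k=k\ell/m$. By (3),
$$\Lambda_*\ell\le|Y|\le m\Lambda_*\log\mathcal F.\tag{9}$$
We now define starting points $q_j$, with $\ell_j=\ell(q_j)\to\infty$, and auxiliary functions $N_j\ge0$.

**Case I: $\Lambda>\Lambda_*$.** Choose $q_j$ with $|Y(q_j)|/\ell_j\to\Lambda$, and put $N_j=0$.

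**Case II: $\Lambda=\Lambda_*$.** Put $r=e^{-\ell/m}$. In this case $\mathcal F=r^{-1+o(1)}$ uniformly as $\ell\to\infty$. Hence every $\lambda_i$ equals $r^{1+o(1)}$. By (2), every point is the centre of a chart with $\delta=r^{1+o(1)}$. In any such chart $d=\delta^{o(1)}$.

For an arbitrary contact form, define $H$ from the Ricci tensor, put $t=\partial\operatorname{tr}H$, and define $V$ by the real part of the trace of the third equation in (6). Then $\mu$ and $c_k$ are pseudohermitian invariants. So $\mu^\sharp$ and $c_k^\sharp$ are smooth real functions on $S$. In a chart, Lemma 1(b) gives
$$\delta\mu^\sharp\approx e^f\mu,\qquad\delta^kc_k^\sharp\approx e^{kf}c_k,\tag{10}$$
and the $c_k$ are constant.

Along a horizontal path of Euclidean unit speed it follows that
$$|\dot c_k^\sharp|\le C|c_k^\sharp|+r^{1/4-k}$$
when $\ell$ is large. Fix a horizontal path from $S$ to $M\setminus S$, and let $q_j$ be its first point with $\ell=j$. Put $r_j=r(q_j)$. Gronwall's inequality gives $c_k^\sharp(q_j)=O(r_j^{1/4-k})$. Define
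$$N_j=\log\Big(1+\sum_k\big(r_j^{k-1/4}c_k^\sharp\big)^2\Big).$$
Then $N_j(q_j)=O(1)$. By (5) and (10), at the centre of any chart with $\ell=(1+o(1))\ell_j$ and $\delta=r_j^{1+o(1)}$ we have
$$|\partial N_j|\lesssim d,\qquad|\Delta N_j|\lesssim d^2.\tag{11}$$
If also $N_j=o(\ell_j)$ at the centre, then the $c_k$ of that chart are negligible.

**Selection.** Suppose that functions $\Phi_j$ satisfy $\Phi_j\le o(\ell_j)$ on $\{\ell_j/2\le\ell\le2\ell_j\}$. Suppose also that $\Phi_j=o(\ell_j)$ at some points where $\ell=(1+o(1))\ell_j$. If $\varepsilon_j\to0$ slowly enough, then
$$\Phi_j-\varepsilon_j(\ell-\ell_j)^2/\ell_j\tag{12}$$
attains its maximum over the compact set $\{|\ell-\ell_j|\le\varepsilon_j\ell_j\}$ at a point where
$$|\ell-\ell_j|\le\varepsilon_j\ell_j/2,\qquad\Phi_j=o(\ell_j).$$
Indeed, it suffices that $\varepsilon_j^3\ell_j$ tend to infinity and dominate the given $o(\ell_j)$ terms.

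In both cases we apply this to
$$\Phi_j=|Y|-\Lambda\ell-N_j+\kappa|z|^2 .$$
Let $\Psi_j$ be the function (12), and let $p_j$ be a maximum point. At $p_j$ we have $|Y|/\ell\to\Lambda$ and $N_j=o(\ell_j)$.

**Lemma 4.** *There is $c_0>0$, independent of $\kappa$ and $C_1$, with the following property. Suppose that $\Psi_j(p_j')\ge\Psi_j(p_j)-o(1)$ and that $\ell(p'_j)-\ell(p_j)$ is bounded. Then $(p_j',c_0/\mathcal F(p'_j))$ is admissible for large $j$.*

*Proof.* Follow a horizontal path from $p'_j$ of length at most $(c_0/\mathcal F(p_j'))^{1/2}$. As long as $\mathcal F\le2\mathcal F(p_j')$, the functions $y_1,\dots,y_m$, $N_j$ and $\kappa|z|^2$ change by $O(\sqrt{c_0})$. This follows from (2), (11) and $C_1\ge\kappa^2$.

The norm is convex and $y_0/|Y|\ge m^{-1/2}$. Near-maximality therefore shows that $\log\mathcal F$ increases by at most $O(\sqrt{c_0})+o(1)$. For small $c_0\le1/2$ this is less than $\log2$, so $\mathcal F$ never reaches $2\mathcal F(p_j')$. ∎

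Let $G_j$ be the chart at $p_j$ with $\delta_j=c_0/\mathcal F(p_j)$. Since $\log(1/\delta_j)\asymp\ell_j$, negligible quantities are $o(1/\ell_j)$.

**Lemma 5.** *If $\kappa$ is large, then a subsequence of the charts $G_j$ is flat.*

*Proof.* In Case I, (9) gives $\log\mathcal F(p_j)\ge(1/m+c)\ell(p_j)$ for some $c>0$. Since $\lambda_{\max}\ge e^{-\ell/m}$, Lemma 3 applies.

In Case II the $c_k$ are negligible. By the Łojasiewicz inequality, $(H,t,V)(0)$ is at negligible distance from a triple as in Lemma 2. If $\mu(0)$ is negligible, we are done. Otherwise $\mu^\sharp(p_j)=r_j^{-1+o(1)}>0$ along a subsequence.

By (10), $|\mu^\sharp|\le r^{-1-o(1)}$ everywhere. So we can apply the selection again, with new $\varepsilon_j$, to
$$\log\mu^\sharp-\ell/m-N_j+\kappa|z|^2,$$
which we set equal to $-\infty$ where $\mu^\sharp\le0$.

Take charts with $\delta=r_j^{1+o(1)}$ at the new maximum points. There $\mu(0)=\delta^{o(1)}>0$, and the $c_k$ are negligible. Lemma 2, (5) and (6) give, at the origin and up to negligible errors,
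$$|\partial\log\mu|^2=\mu,\qquad\Delta\log\mu=(m+1)\mu,\qquad\Delta\ell\le Cd^2 .$$
The first derivative test gives $|\partial\ell|^2\lesssim\mu+\kappa^2d^2$. The second derivative test gives
$$0\ge(m+1)\mu+(\kappa-C)d^2-o(1)|\partial\ell|^2-\text{negligible}.$$
For $\kappa>C+1$ this is impossible, since $\mu$ is not negligible. ∎

## 6. The limit is a cone

Let
$$\mathcal D=\{(s,b)\in\mathbb C\times\mathbb C^m:\ e^{2\operatorname{Re}s}+|b|^2<1\}.$$
The map $(s,b)\mapsto(e^s,b)$ makes $\mathcal D$ the universal cover of the ball minus a hyperplane. The Cayley transform identifies $\partial\mathcal D$ with the universal cover $\Sigma$ of $\mathbb H\setminus\{\zeta_1=0\}$.

**Proposition 6.** *There is an automorphism $\gamma$ of $\mathcal D$ that is either the identity or of the form*
$$\gamma(s,b)=(s+i\vartheta,Ub),\qquad\vartheta>2\pi,\quad U\text{ unitary},$$
*and there are CR local diffeomorphisms $G_j:\partial\mathcal D\cap\{|s|<R_j\}\to S$, with $R_j\to\infty$, such that on each compact set and for large $j$:*

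*(i) $G_j\circ\gamma_j=G_j$, where $\gamma_j\to\gamma$ are lifts of automorphisms of the ball;*

*(ii) $G_j(x)=G_j(x')$ implies $x'=\gamma_j^kx$, with $k$ bounded independently of $j$.*

*If $\gamma$ is the identity, so is $\gamma_j$.*

*Proof.* **Step 1: the maximum principle.** In the flat charts of Lemma 5 we have $|DG_j|^2\lesssim1/C_1$ and $df\approx\alpha$. By interpolation, $f$ is small in any prescribed $C^k$ when $C_1$ is large. Since $\theta/\delta_j=e^{-f}\hat\theta$, we can fix $C_1$ so that $\delta_j\mathcal K(p_j)<c_0$ for large $j$.

Then $\mathcal F(p_j)=\mathcal F_1(p_j)$. So $p_j$ remains a maximum point if we replace $\mathcal F$ by the smooth function $\mathcal F_1\le\mathcal F$ in the definition of $y_0$. We make this replacement in Steps 1 and 2.

Now $e^{y_0}$ is the squared norm of the tensor with components
$$\sqrt{C_1}\,E_1\otimes(E_1\otimes\cdots\otimes E_m),\qquad E_1\otimes\cdots\otimes(\nabla^\sharp)^{1,0}E_k\otimes\cdots\otimes E_m\quad(1\le k\le m).$$
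Let $e_0$ be this tensor, normalized so that $|e_0(0)|=1$. By Lemma 1(c), flatness and the Ricci identity, the $(0,1)$ derivatives and Reeb derivatives of $e_0,\dots,e_m$ are negligible.

The usual computation for holomorphic sections of a flat bundle gives $\Delta\log|e_k|^2\ge0$ at the origin, up to negligible errors. With such errors, (5) then gives
$$\Delta y_k\ge-Cd^2\quad(0\le k<m),\qquad|\Delta\ell|\le Cd^2 .$$
Let $(\partial Y)^\perp$ be the component of $\partial Y$ orthogonal to $Y$. The gradient $\partial\ell$ is bounded, so the second derivative test for $\Psi_j$ yields
$$0\ge\frac{|(\partial Y)^\perp|^2}{|Y|}+(\kappa-C)d^2-o(1/\ell_j).$$
The constant $C$ depends only on $(M,\theta,T)$, so we may assume $\kappa>C+1$. Since $|Y|\asymp\ell_j$, we conclude that
$$d\to0,\qquad(\partial Y)^\perp\to0 .$$

Let $a_k=\lim y_k/\ell$ and $a=\lim(\log\mathcal F)/\ell$, evaluated at $p_j$. Then
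$$a_m=1,\qquad a_0=a+\sum_{k=1}^ma_k,\qquad\sum_{k=0}^{m-1}a_k^2=\Lambda^2,\qquad0<a_1\le a,$$
and all $a_k$ are positive. The first derivative test gives $\partial|Y|=\Lambda\,\partial\ell+o(1)$. Hence, at the origin,
$$\partial y_k=a_k\,\partial\ell+o(1).\tag{13}$$

**Step 2: the limit in one chart.** Since $d\to0$, we have $G_j-G_j(0)\to0$ and $f\to0$ smoothly. The curvature and torsion of $\theta/\delta_j$ tend to zero, so $u\to0$ by the differential system in the proof of Lemma 1. The $e_k$ converge smoothly to holomorphic tensors in $\zeta$, which we again call $e_k$. The direction of $e_m$ is constant, so $\log|e_m|^2$ is pluriharmonic.

Maximality and convexity of the norm give
$$\sum_{k=0}^{m-1}a_k\log|e_k|^2\le\Lambda^2\log|e_m|^2,\tag{14}$$
with equality at $0$. By the strong maximum principle, equality holds everywhere, and each plurisubharmonic function $\log|e_k|^2$ is pluriharmonic. So each $e_k$ has constant direction.

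For $k\ge1$ write $e_k=e^{g_k}e_k(0)$ with $g_k(0)=0$, and put $g=g_m$. The first component of $e_0$ vanishes in the limit, because $d\to0$. Constancy of the direction of $e_0$ thus says that $(dg_1,\dots,dg_m)$ is a scalar function times its value at $0$, and this value is nonzero. By (13), $g_k=a_kg$. After a unitary change of coordinates, $g$ depends only on $\zeta_1$.

Equality in (14) now says that $\log|g'|^2-2a\operatorname{Re}g$ is constant. Hence $e^{-ag}$ is a nonconstant affine function of $\zeta_1$. After a Heisenberg translation,
$$e_k=\zeta_1^{-a_k/a}\cdot\text{const}\quad(1\le k\le m),\qquad\delta_j\mathcal F_1\to\text{const}\cdot|\zeta_1|^{-2}.\tag{15}$$
The maps $(G_j-p_j)/d$ converge to a holomorphic map $G_\infty$ with $dG_\infty=e_1$. Since this form is closed,
$$dG_\infty=v\,\zeta_1^{-\beta}d\zeta_1,\qquad0\ne v\in\mathbb C^n,\qquad\beta=a_1/a\in(0,1].\tag{16}$$

**Step 3: continuation.** Wherever the convergence (15) holds, $\Psi_j\circ G_j\ge\Psi_j(p_j)-o(1)$. Maximality then forces $\mathcal F/\mathcal F_1\to1$ there. Lemmas 4 and 1 give a new chart about each such point, of radius comparable to $|\zeta_1|$.

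In the new chart $d\to0$. The curvature tends to zero near its centre, and hence throughout by (6). The transition maps are projective and converge to a Heisenberg similarity. By the identity theorem, (15) and (16) persist in the new chart.

So $G_j$ continues along any compact family of paths avoiding $\{\zeta_1=0\}$, for large $j$. By the monodromy theorem, the $G_j$ are eventually defined on every compact subset of $\Sigma$. There $G_j^*\theta/\delta_j\to\theta_0$, and (15) and (16) hold.

**Step 4: uniform local injectivity.** We claim that if $x_j,x_j'\to x$ and $G_j(x_j)=G_j(x_j')$, then $x_j=x'_j$ for large $j$.

Choose unitary coordinates in $\mathbb C^n$ such that $z^1,\dots,z^m$ correspond to the singular directions of $E(p_j)$, in decreasing order. Arrange that $M$ is locally a graph over $(z^1,\dots,z^m,\operatorname{Re}z^n)$.

For each $k\le m$, normalize the form $dG_j^1\wedge\dots\wedge dG_j^k$ by the factor used for $e_k$. By (15) it converges smoothly to a nowhere vanishing decomposable $(k,0)$-form in $d\zeta$. Here its contraction with $\delta_jT$ tends to zero, because $|E_k|\gtrsim\sqrt{\delta_j}\,|E_{k-1}|$.

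Thus the fibres of $(G_j^1,\dots,G_j^k)$ form smoothly convergent foliations. On a leaf of the $(k-1)$st foliation, a suitable affine normalization of $G_j^k$ converges to a submersion to $\mathbb C$. By induction, $x_j$ and $x'_j$ lie in the same local leaf of every one of these foliations. The last leaf is an arc on which $\operatorname{Re}G_j^n$ is strictly monotone. This proves the claim.

**Step 5: identifications.** Suppose that $G_j(x_j)=G_j(x'_j)$, with $x_j,x_j'$ in a compact set. The germ $G_j^{-1}\circ G_j$ taking $x_j$ to $x'_j$ is projective. By continuation, it preserves $G_j$ on compact sets.

Since $G_j^*\theta/\delta_j\to\theta_0$, these germs subconverge to a Heisenberg isometry. The limit preserves $|\zeta_1|$, by (15) with $k=m$. It therefore lifts to $\Sigma$, and the lift preserves $G_\infty$.

After passing to a subsequence, all such limits form a subgroup
$$\Gamma'\subset\mathbb R\times\big(\mathbb H'\rtimes U(m-1)\big).$$
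Here $\mathbb R$ acts on $\arg\zeta_1$, and $\mathbb H'=\{\zeta_1=0\}$. By Step 4, $\Gamma'$ is discrete and acts freely.

Compose $G_j$ with Heisenberg dilations whose factors tend to zero sufficiently slowly. By discreteness and a diagonal argument, the group of limiting identifications becomes
$$\Gamma=\Gamma'\cap\big(\mathbb R\times U(m-1)\big).$$
Elements of $U(m-1)$ have fixed points in $\Sigma$, so $\Gamma$ projects injectively onto a discrete subgroup of $\mathbb R$. Thus $\Gamma$ is trivial, or is generated by an element $\gamma$ with angle $\vartheta>0$.

Finally, $\Gamma$ preserves $G_\infty$. If $\beta=1$, then $G_\infty=v\log\zeta_1+\text{const}$, so $\Gamma$ is trivial. If $\beta<1$, then a generator satisfies $e^{i(1-\beta)\vartheta}=1$, so $\vartheta\ge2\pi/(1-\beta)>2\pi$. The Cayley transform puts $\gamma$ in the stated form. ∎

## 7. The Bergman kernel

Let $\Gamma=\langle\gamma\rangle$ be as in Proposition 6. On $\mathcal D/\Gamma$ we use the Bergman kernel of square-integrable holomorphic $n$-forms.

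**Proposition 7.** *If $J_\Omega\equiv J_n$, then $J_{\mathcal D/\Gamma}\equiv J_n$.*

*Proof.* **Extension to the interior.** The slices $s=\text{const}$ of $\mathcal D$ are balls that shrink to points as $\operatorname{Re}s\to0$. By the Lewy and Hartogs extension theorems, CR functions on $\partial\mathcal D\cap\{|s|<R_j\}$ extend holomorphically to $\mathcal D\cap\{|s|<R_j\}$, smoothly up to $\partial\mathcal D$.

Extend $G_j$ in this way. Its Jacobian is nonzero on $\partial\mathcal D$, and the reciprocal of the Jacobian also extends. So $G_j$ is a local diffeomorphism up to the boundary. It maps an inner collar of $\partial\mathcal D$ into $\Omega$. The continuity principle, applied to the slices, shows that it maps all interior points into $\Omega$.

Property (i) extends to the interior by uniqueness. To extend (ii), put
$$\psi_0=-\log|s-1|+e^{2\operatorname{Re}s}+|b|^2-1 .$$
This function is nonpositive and strictly plurisubharmonic, with compact superlevel sets in $\overline{\mathcal D}$. For fixed $L$ consider
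$$\{(x,x'):G_j(x)=G_j(x'),\ \psi_0(x)+\psi_0(x')\ge-L\}.$$
By the maximum principle, each component of this set contains a pair of boundary points. That pair lies on the graph of some $\gamma_j^k$. These graphs are open and closed in the set, since $G_j$ is locally injective. So (ii) holds in the interior.

**Embeddings.** If $\Gamma$ is nontrivial, precompose $G_j$ on the strip $0\le\operatorname{Im}s\le\vartheta$ with
$$x\mapsto\exp\big(\varrho(\operatorname{Im}s)\log(\gamma_j\gamma^{-1})\big)x .$$
Here $\varrho$ is smooth, equal to $0$ near $0$ and to $1$ near $\vartheta$, and the exponential is taken in the automorphism group of the ball. By (i) and (ii), we obtain smooth embeddings $\tilde G_j$ of larger and larger compact parts of $\overline{\mathcal D}/\Gamma$ into $\overline\Omega$. They take boundary to boundary and interior to interior, and locally $G_j^{-1}\tilde G_j\to\mathrm{id}$ smoothly. If $\Gamma$ is trivial, put $\tilde G_j=G_j$.

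**Convergence of kernels.** Let $K_j=(K_\Omega\circ G_j)|\det G_j'|^2$. Pullbacks of holomorphic forms of norm one on $\Omega$ form a normal family. By Fatou's lemma, their limits have norm at most one on $\mathcal D/\Gamma$. So the $K_j$ are locally bounded, and $\limsup K_j\le K_{\mathcal D/\Gamma}$.

For the reverse inequality, put $\psi=\psi_0$ if $\Gamma$ is trivial, and
$$\psi=\operatorname{Re}s+e^{2\operatorname{Re}s}+|b|^2-1$$
otherwise. Then $\psi\le0$ is strictly plurisubharmonic, with compact superlevel sets in $\overline{\mathcal D}/\Gamma$. Fix $L$. For large $j$, the function
$$\psi_j=\max(\psi\circ\tilde G_j^{-1},-3L),$$
extended by $-3L$, is plurisubharmonic on $\Omega$. The weight $\varphi=e^{\psi_j/L}$ lies between $0$ and $1$. Where $\psi_j\ge-2L$ it satisfies
$$i\partial\bar\partial\varphi\ge e^{-2}\big(L^{-2}\,i\partial\psi_j\wedge\bar\partial\psi_j+L^{-1}\,i\partial\bar\partial\psi_j\big).$$

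Let $F$ be a square-integrable holomorphic $n$-form on $\mathcal D/\Gamma$ that is smooth up to the boundary. Such forms are dense, by the Fourier expansions used below. Let $F_j$ be the $(n,0)$-part of its pushforward by $\tilde G_j$. Take a cutoff $\chi$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,0]$.

Hörmander's estimate with weight $\varphi$ gives a solution of $\bar\partial w_j=\bar\partial\big(\chi(\psi_j/L)F_j\big)$ with
$$\limsup_j\|w_j\|^2\le C\int_{\{\psi<-L\}}|F|^2,$$
where $C$ is independent of $L$. The term containing $\bar\partial F_j$ contributes nothing in the limit, because $G_j^{-1}\tilde G_j\to\mathrm{id}$.

Use the holomorphic forms $\chi(\psi_j/L)F_j-w_j$ in the extremal characterization of $K_\Omega$, and then let $L\to\infty$. This gives $\liminf K_j(x)\ge|F(x)|^2/\|F\|^2$.

Hence $K_j\to K_{\mathcal D/\Gamma}$. By Montel's theorem applied to the polarized kernels, all derivatives converge. The equation $\det(\partial\bar\partial\log K_j)=J_nK_j$ passes to the limit. ∎

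**Proposition 8.** *$J_{\mathcal D/\Gamma}\not\equiv J_n$.*

*Proof.* **Trivial $\Gamma$.** Put $\sigma=-2\operatorname{Re}s$ and $(x)_k=x(x+1)\cdots(x+k-1)$. The Fourier transform in $\operatorname{Im}s$ and the Taylor expansion in $b$ give
$$K_{\mathcal D}=\frac1{\pi^n}\sum_{\nu\in\mathbb N^m}\frac{|b^\nu|^2}{\nu!}\int_0^\infty(x)_{n+|\nu|}\,e^{-x\sigma}dx .$$
On $b=0$ the Bergman metric is diagonal. As $\sigma\to\infty$,
$$K_{\mathcal D}\sim\frac{(n-1)!}{\pi^n\sigma^2},\qquad g_{s\bar s}\sim\frac2{\sigma^2},\qquad g_{b_i\bar b_i}\to n .$$
So $J_{\mathcal D}\to2n^n\pi^n/n!$. This is less than $J_n$, because $(1+1/n)^n>2$ for $n\ge2$.

**Cyclic $\Gamma$.** Diagonalize $U$, and put $\omega=2\pi/\vartheta<1$. An orthogonal basis of the Bergman space consists of the forms $e^{xs}b^\nu\,ds\wedge db$, where $x$ runs through the positive elements of a coset of $\omega\mathbb Z$ that depends on $\nu$.

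Let $x_0$ be the least such exponent for $b^\nu=1$, and let $x_i$ be the least for $b^\nu=b_i$. Put
$$F=e^{x_0s}ds\wedge db,\qquad\Theta_0=e^{\omega s},\qquad\Theta_i=e^{(x_i-x_0)s}b_i\quad(1\le i\le m).$$
With $k_i=(x_i-x_0)/\omega$, the map $\Theta$ is a biholomorphism of $\mathcal D/\Gamma$ onto
$$\mathcal R=\Big\{0<|z_0|<1,\ \ \sum_{i=1}^m|z_i|^2|z_0|^{-2k_i}<1-|z_0|^{2/\omega}\Big\}.$$

Retaining the lowest terms of the kernel gives, on $b=0$ as $\operatorname{Re}s\to-\infty$,
$$J_{\mathcal D/\Gamma}=(1+o(1))\left|\frac{d\Theta_0\wedge\dots\wedge d\Theta_m}{F}\right|^2\frac{\|F\|^{2n+2}}{\prod_{i=0}^m\|\Theta_iF\|^2}.$$
The quotient of forms is $\omega e^{cs}$ for some real $c$. Suppose that $J_{\mathcal D/\Gamma}\equiv J_n$. Then $c=0$, and
$$J_n=\frac{\operatorname{vol}(\mathcal R)^{n+1}}{\prod_{i=0}^m\int_{\mathcal R}|z_i|^2}.\tag{17}$$

The right side of (17) is invariant under diagonal linear maps, and it equals $J_n$ for a ball. Apply a diagonal map that makes the $n$ integrals in the denominator equal. Among sets of given volume, the centred ball is the unique minimizer of $\int|z|^2$, up to null sets. So (17) forces $\mathcal R$ to be a diagonal ellipsoid, up to a null set.

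This requires $x^{k_i}(1-x^{1/\omega})$ to be a constant multiple of $1-x$ on $(0,1)$. Hence $k_i=0$ and $\omega=1$, a contradiction. ∎

Propositions 6, 7 and 8 prove Theorem B, and with it Theorem A. ∎

## References

[A] H. Alexander, *Holomorphic mappings from the ball and polydisc*, Math. Ann. 209 (1974).

[B] R. L. Bryant, *Bochner–Kähler metrics*, J. Amer. Math. Soc. 14 (2001), 623–715.

[BS] H. P. Boas, E. J. Straube, *De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\bar\partial$-Neumann problem*, J. Geom. Anal. 3 (1993).

[C] S.-Y. Cheng, *Open problems*, Conference on Nonlinear Problems in Geometry, Katata, 1979.

[E] M. Engliš, *Pseudolocal estimates for $\bar\partial$ on general pseudoconvex domains*, Indiana Univ. Math. J. 50 (2001).

[EG] P. Ebenfelt, S. Ganguly, *Rigidity of extremal and cscK Bergman metrics on pseudoconvex domains*, arXiv:2610.04590.

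[FS] G. B. Folland, E. M. Stein, *Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group*, Comm. Pure Appl. Math. 27 (1974).

[FW] S. Fu, B. Wong, *On strictly pseudoconvex domains with Kähler–Einstein Bergman metrics*, Math. Res. Lett. 4 (1997).

[GG] A. R. Gover, C. R. Graham, *CR invariant powers of the sub-Laplacian*, J. Reine Angew. Math. 583 (2005).

[HHL] C.-Y. Hsiao, X. Huang, X. Li, *Localization of Bergman kernels and the Cheng–Yau conjecture on real analytic pseudoconvex domains*, arXiv:2604.05542.

[HL] X. Huang, X. Li, *Bergman–Einstein metric on a Stein space with a strongly pseudoconvex boundary*, Comm. Anal. Geom. 31 (2023).

[HX] X. Huang, M. Xiao, *Bergman–Einstein metrics, a generalization of Kerner's theorem and Stein spaces with spherical boundaries*, J. Reine Angew. Math. 770 (2021).

[J] R. S. Jaiswal, *On the Bergman metric near exponentially flat infinite type boundary points*, arXiv:2607.24444.

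[LL] X. Li, T. Liu, *CSC Bergman metrics are Einstein on pseudoconvex domains*, arXiv:2609.24853.

[NS] S. Nemirovski, R. Shafikov, *Conjectures of Cheng and Ramadanov*, Russian Math. Surveys 61 (2006).

[SX] N. Savale, M. Xiao, *Kähler–Einstein Bergman metrics on pseudoconvex domains of dimension two*, arXiv:2309.10595.

[W] S. M. Webster, *On the pseudo-conformal geometry of a Kähler manifold*, Math. Z. 157 (1977).

[Y] S.-T. Yau, *Problem section*, Seminar on Differential Geometry, Ann. of Math. Stud. 102 (1982).

[Yu] Y. Yuan, *Yau's conjecture on smooth Reinhardt domains*, arXiv:2608.23089.

[Z] L. Zalcman, *Normal families: new perspectives*, Bull. Amer. Math. Soc. 35 (1998).
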